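\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem*{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Quasisymmetric Conjugacies\\ at and Below the Quadratic Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quasisymmetric rigidity of S-unimodal maps fails for every critical order
between $1$ and $2$. For almost every value of the entropy above
$\log\sqrt2$, a conjugacy between such maps is either smooth or nowhere
quasisymmetric. Rigidity also fails at order $2$, for $C^2$ maps with a
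non-degenerate critical point and negative Schwarzian derivative.
\end{abstract}

\section{Introduction}
\subsection{The classification problem}

\paragraph{Quasisymmetric rigidity.}
An increasing homeomorphism $h$ of an interval is $M$-{\em quasisymmetric}, or
$M$-qs, if
\[ M^{-1}\le \frac{h(x+t)-h(x)}{h(x)-h(x-t)}\le M \]
whenever the ratio is defined. Following Sullivan, one asks whether a
topological conjugacy between unimodal maps without periodic attractors must be
quasisymmetric. The critical orders have to agree, as Fibonacci maps show
\cite{CvS}. The full statement would therefore read:
\begin{quote}
$(\ast)$ Conjugate S-unimodal maps with the same critical order $\ell>1$ and
with aperiodic kneading sequence are quasisymmetrically conjugate.
\end{quote}

\paragraph{Earlier results.}
Jakobson and \'Swi\c{a}tek \cite{JS} proved $(\ast)$, with a uniform constant,
for three times differentiable maps of order $2$ with what they call basic
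dynamics. Real quadratic polynomials were treated in \cite{GS} and \cite{Ly},
and real polynomials with real critical points of even order in \cite{KSS}.
The most general theorem is that of Clark and van Strien \cite{CvS}. It gives
$(\ast)$ for all combinatorics when $f=f(0)-\psi^{\ell}$, where $\psi$ is a
$C^3$ diffeomorphism and $\ell$ is an even integer.

These proofs are complex-analytic and need an integer order. Real methods
suggested that this restriction is technical. Rigidity holds for all real
orders for critical circle homeomorphisms \cite{EdF}, and for topologically
exact interval maps with non-recurrent critical points and repelling periodic
orbits \cite{Li}. As to smoothness, Clark and van Strien expect counterexamples
in the class $C^2$, but do not construct any.

\paragraph{The contribution of this paper.}
We disprove $(\ast)$ for every $\ell\in(1,2)$, and we find the quasisymmetric
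classification which replaces it. For typical combinatorics, the
quasisymmetric classes are the {\em smooth} conjugacy classes. At $\ell=2$ we
give a counterexample of class $C^2$. So the theorem of \cite{JS}, once it is
extended to all combinatorics, admits neither a lower critical order nor a
critical point which is merely non-degenerate of class $C^2$.

\paragraph{What is left open.}
We neither prove nor disprove $(\ast)$ when $\ell>2$ is not an even integer.
The obstruction found here is absent in that range.

\subsection{Maps and their combinatorics}

\paragraph{Assumptions.}
\begin{defi}
For $\ell>1$, the class $\C_\ell$ consists of the maps
\[ f(x)=v-|\psi(x)|^{\ell} \]
of $[-1,1]$ into itself such that $\psi$ is odd and $C^3$, $\psi'>0$,
$f(\pm1)=-1$, and the Schwarzian derivative of $f$ is negative for $x\ne0$.
\end{defi}

The point $v$ is the critical value and $[f(v),v]$ is the {\em core}. The
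topological models are the tent maps $T_s(x)=s(1-|x|)-1$, always with
$\sqrt2<s<2$. Every subinterval of the core of $T_s$ eventually covers the
core. Periodic points are dense in the core, and preimages of $0$ are dense in
$[-1,1]$. A conjugacy between two of our maps is increasing and odd. When $h$
conjugates $f$ to $g$, the objects which belong to $g$ carry a hat.

\paragraph{Standard facts.}
\begin{fact}\label{fa:tent}
Topological entropy is $C^1$-continuous at unimodal maps of positive entropy
{\rm\cite{Mi}}. A concave map $f\in\C_\ell$ of entropy $\log s$ is
semi-conjugate to $T_s$ by a monotone map which fixes $0$. If $0$ is not
periodic for $T_s$, this map is a conjugacy. If $f\in\C_\ell$ is conjugate to a
tent map, all its periodic orbits are hyperbolic repelling.
\end{fact}
These are the usual consequences of kneading theory \cite{MT}, Singer's theorem
\cite{dMvS}, and the absence of wandering intervals \cite{vSV}.

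\begin{fact}[Koebe principle, \cite{dMvS}]\label{fa:koebe}
Let $F:W\to U$ be a diffeomorphism with negative Schwarzian derivative, and let
$J\subset U$ satisfy $|J|\le\delta\dist(J,\partial U)$. Then the ratio of any
two values of $F'$ on $F^{-1}(J)$ is at most $(1+\delta)^2$.
\end{fact}

\begin{fact}[\cite{Ah}]\label{fa:qs}
For each $M$ there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$|h(I)|/|h(J)|\le\eta(|I|/|J|)$ for every $M$-qs map $h$ and all adjacent
intervals $I,J$. A sequence of $M$-qs maps which fix $0$ and $1$, and whose
domains exhaust $\R$, has a subsequence converging locally uniformly to an
$M$-qs homeomorphism of $\R$.
\end{fact}

\paragraph{Free returns.}
\begin{defi}
Let $U$ be an open interval. A time $n$ is $U$-{\bf free} if $f^n$ maps some
interval $W\ni v$ homeomorphically onto $U$. The map $f$ has {\bf dense free
returns} if, for some $U$, the points $f^n(v)$ with $n$ $U$-free are dense in
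$U$.
\end{defi}
This is a topological condition. It implies that $U$ lies in the core and that
the critical orbit is infinite.

\subsection{Orders below two}

\paragraph{The main result.}
\begin{theorem}\label{th:1}
Let $f\in\C_\ell$ and $g\in\C_{\hat\ell}$ be conjugate to the same tent map,
and suppose that it has dense free returns. If the conjugacy $h$ from $f$ to
$g$ is quasisymmetric on some interval, then $\ell=\hat\ell$. If in addition
$\ell<2$, then $h$ is a $C^3$ diffeomorphism of $(-1,1)$.
\end{theorem}

The combinatorial assumption holds typically.

\begin{prop}\label{prop:typical}
The map $T_s$ has dense free returns for a set of slopes which is residual and
of full Lebesgue measure in $(\sqrt2,2)$.
\end{prop}

\begin{cor}
For every $\ell\in(1,2)$ there is $s_0<2$ such that, for almost every
$s\in(s_0,2)$, the class $\C_\ell$ contains a continuum of maps conjugate to
$T_s$, no two of which are quasisymmetrically conjugate.
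\end{cor}

The maps in the Corollary are explicit small perturbations of
$b(1-|x|^\ell)-1$. For $\ell=2$ the same formulas give maps which are
quasisymmetrically conjugate by \cite{CvS}, but not smoothly conjugate. Thus
the second assertion of Theorem~\ref{th:1} is false at $\ell=2$.

\paragraph{The plan of the proof.}
We study the limits of rescalings of $h$ at the critical point. A free return
shows that this family is invariant under a pull-back by $|x|^\ell$, with the
critical value placed at an arbitrary point. This is a small-scale limit of the
pull-back used by Sullivan and in \cite{JS}.

Many pull-backs with a distant critical value act as a M\"obius change of
coordinate. One further pull-back acts on cross-ratios by an explicit function.
For $\ell=2$ this function is Landen's classical transformation, which is an
isometry in a suitable coordinate. For $\ell<2$ it is expanding. Hence any
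difference between a cross-ratio and its image can be enlarged, and
quasisymmetry forces all the limits to be linear. Section~\ref{sec:pull}
contains this argument, which involves no dynamics.

\subsection{Order two}

\paragraph{Statement.}
\begin{theorem}\label{th:2}
There are even unimodal maps $f$ and $g$ of $[-1,1]$, conjugate to the same tent
map, with the following properties.
\begin{enumerate}
\item The map $f$ is $C^\infty$. The map $g$ is $C^2$, and is $C^\infty$ away
from $0$.
\item Both have negative second derivative everywhere, and negative Schwarzian
derivative away from $0$.
\item The conjugacy between them is not quasisymmetric.
\end{enumerate}
\end{theorem}

\paragraph{Comment.}
An isometry preserves errors, so at order $2$ small errors made at different
scales can be added up. This mechanism differs from the saddle-node cascades
proposed in \cite{CvS}. Our map has the form $g=g(0)-\psi^2$ with $\psi$ a
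$C^1$ diffeomorphism. We make no claim about the narrower class in which $\psi$
is $C^2$.

\section{Pull-backs of homeomorphisms of the line}\label{sec:pull}
\subsection{Closed families}

Fix $\ell>1$. For an increasing homeomorphism $H$ of $\R$ and $w\in\R$, put
\begin{equation}\label{eq:P}
P_wH(x)=\sgn(x)\left(\frac{H(w+|x|^\ell)-H(w)}{H(w+1)-H(w)}\right)^{1/\ell}.
\end{equation}
For $p\ge w$, this odd map sends $(p-w)^{1/\ell}$ to a fixed positive multiple
of $(H(p)-H(w))^{1/\ell}$.

\begin{defi}
A non-empty family $\T$ of odd increasing homeomorphisms of $\R$ is
$\ell$-{\bf closed} if its members are $M$-qs with a common $M$, and
$P_wH\in\T$ for all $H\in\T$ and $w\in\R$.
\end{defi}

\paragraph{Ratios.}
The {\em ratio} of a triple $p_1<p_2<p_3$ is $r=(p_2-p_1)/(p_3-p_1)$. Given an
$\ell$-closed family, let $\Sigma$ be the closure in $(0,1)^2$ of the set of
pairs $(r,\hat r)$, where $r$ is the ratio of a triple and $\hat r$ is the
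ratio of its image under some $H\in\T$. By Fact~\ref{fa:qs}, for each $r$ the
set $\{\hat r:(r,\hat r)\in\Sigma\}$ is compact and non-empty. Since the maps
are odd, $(r,\hat r)\in\Sigma$ implies $(1-r,1-\hat r)\in\Sigma$.

\subsection{Sending a point to infinity}

The {\em cross-ratio} of $p_0<p_1<p_2<p_3$ is
\[ X=\frac{(p_2-p_1)(p_3-p_0)}{(p_3-p_1)(p_2-p_0)} . \]

\begin{lem}\label{lem:mobius}
Let $X$ be the cross-ratio of a quadruple and $\hat X$ that of its image under
some $H\in\T$. Then $(X,\hat X)\in\Sigma$.
\end{lem}
\begin{proof}
Put $D=\log\frac{p_1-p_0}{p_3-p_1}$, and let $r$ be the ratio of $p_1,p_2,p_3$.
Then
\begin{equation}\label{eq:Xr}
1\le X/r\le 1+e^{-D}.
\end{equation}
We will make $D$ large while hardly changing $X$ and $\hat X$.

Fix a small $u>0$ and put $w=p_0-(p_3-p_0)/u$. One {\em step} replaces $H$ by
$P_wH$ and each $p_i$ by $(p_i-w)^{1/\ell}$. To compute its effect, rescale so
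that $p_i-w=1+x_i$, with $0=x_0<x_1<x_2<x_3=u$. Let $\gamma=(1-1/\ell)/2$. A
difference quotient is an average of the derivative, so
\[ \log\frac{(1+x_j)^{1/\ell}-(1+x_i)^{1/\ell}}{x_j-x_i}
   =-\log\ell-\gamma(x_i+x_j)+O(u^2), \]
with a constant which depends only on $\ell$. Therefore the step changes $D$ by
$\gamma u+O(u^2)$. It changes $\log X$ by $O(u^2)$, because the linear terms
cancel. The same formulas hold for $\hat D$ and $\hat X$, with $u$ replaced by
\[ \hat u=\frac{H(p_3)-H(p_0)}{H(p_0)-H(w)}\le\eta(u). \]
So if $u$ is small, each step increases $D$ by an amount between $\gamma u/2$
and $1$, and increases $\hat D$ by at least $\gamma\hat u/2$.

Fix a large $L$. Repeat the step, with the same $u$, until $D\ge L$ for the
first time. All maps obtained belong to $\T$, so at the end
\[ L\le D\le L+1,\qquad -\log\eta(e^{-L})\le\hat D\le\log\eta(e^{L+1}). \]
Hence the sums of $u$ and of $\hat u$ over all steps are bounded independently
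of $u$. The total changes of $\log X$ and $\log\hat X$ are thus at most $C_Lu$
and $C_L\eta(u)$, where $C_L$ does not depend on $u$. Let $u\to0$ and then
$L\to\infty$. By (\ref{eq:Xr}) and its analogue for the image, the final pair
of ratios tends to the original pair $(X,\hat X)$.
\end{proof}

\subsection{The action on ratios}

Define a map of $(0,1)$ onto itself by
\[ \theta(r)=\left(\frac{1-r^{1/\ell}}{1+r^{1/\ell}}\right)^2 . \]

\begin{lem}\label{lem:landen}
If $(r,\hat r)\in\Sigma$, then $(\theta(r),\theta(\hat r))\in\Sigma$.
\end{lem}
\begin{proof}
By continuity we may assume that the pair comes from a triple $p_1<p_2<p_3$ and
a map $H\in\T$. Up to scale factors, $P_{p_1}H$ sends the quadruple
$(-1,-k,k,1)$ to $(-1,-\hat k,\hat k,1)$, where $k=r^{1/\ell}$ and
$\hat k=\hat r^{1/\ell}$. The first has cross-ratio $4k/(1+k)^2=1-\theta(r)$,
and the second has cross-ratio $1-\theta(\hat r)$. Now use
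Lemma~\ref{lem:mobius} and the symmetry of $\Sigma$.
\end{proof}

\begin{lem}\label{lem:expand}
In the coordinate $y(r)=\log\frac{1-r}{2\sqrt r}$, the map $\theta$ is a
decreasing diffeomorphism of $\R$. If $\ell=2$, it is $y\mapsto-y$. If
$\ell<2$, its derivative is everywhere less than $-1$.
\end{lem}
\begin{proof}
Write $r=e^{-2t}$ and $\alpha=2/\ell$. Then $y(r)=\log\sinh t$ and
$\theta(r)=\tanh^2(t/\ell)$. It follows that
$y(\theta(r))=-\log\sinh(\alpha t)$. The derivative of $\theta$ in the
coordinate $y$ is
\[ -\frac{\alpha t\coth(\alpha t)}{t\coth t}, \]
and $t\coth t$ is strictly increasing for $t>0$.
\end{proof}

We denote the unique fixed point of $\theta$ by $r_*$.

\begin{prop}\label{prop:linear}
If $1<\ell<2$, every member of an $\ell$-closed family is linear.
\end{prop}
\begin{proof}
Among the pairs $(r_*,\hat r)\in\Sigma$, choose one which maximizes
$|y(\hat r)-y(r_*)|$. By Lemma~\ref{lem:landen}, the pair
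$(r_*,\theta(\hat r))$ is also in $\Sigma$. By Lemma~\ref{lem:expand} it gives
a larger value, unless $\hat r=r_*$. So the maximum is $0$, and each $H\in\T$
sends triples of ratio $r_*$ to triples of ratio $r_*$.

Given $a<b$, consider the set where $H$ agrees with its affine interpolation on
$[a,b]$. It is closed, contains $a$ and $b$, and has a point strictly between
any two of its points. So it is all of $[a,b]$. Thus $H$ is affine, and being
odd it is linear.
\end{proof}

\section{Tangents of the conjugacy}\label{sec:tangent}
\subsection{Free returns at small scales}

Let $f\in\C_\ell$, and let $n$ be a $U$-free time with interval $W$. The map
$E=f^{n+1}$ on $f^{-1}(W)$ is even, and monotone on each side of $0$. The sign
of $E(x)-E(0)$ for $x\ne0$ will be called the {\em sign} of the return.

\begin{lem}\label{lem:power}
Let $r$ have the sign of the return, and let $\rho>0$ solve $E(\rho)=E(0)+r$.
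If $|r|/\dist(E(0),\partial U)\to0$ and $\rho\to0$, then
\[ \frac{E(\rho x)-E(0)}{r}\longrightarrow|x|^\ell \]
locally uniformly in $x$. The rate depends on $f$ only through $\ell$ and the
germ of $\psi$ at $0$.
\end{lem}
\begin{proof}
We have $E(\rho x)=f^n(v-|\psi(\rho x)|^\ell)$ and
$\psi(\rho x)/\psi(\rho)\to x$. By Fact~\ref{fa:koebe}, for each fixed $R$ the
distortion of $f^n|W$ on the preimage of $[E(0)-R|r|,E(0)+R|r|]$ tends to $1$.
\end{proof}

\subsection{The family of tangents}

From now to the end of this section we assume the hypotheses of
Theorem~\ref{th:1}, including quasisymmetry of $h$ on some interval.

\paragraph{Definition of tangents.}
For $r\ne0$ put
\[ h_{z,r}(x)=\frac{h(z+rx)-h(z)}{h(z+r)-h(z)} . \]
A {\em tangent} at $z$ with sign $\sigma=\pm1$ is a homeomorphism of $\R$ which
is a locally uniform limit of $h_{z,r_j}$, where $r_j\to0$ and
$\sigma r_j>0$.

If $Df^m(z)\ne0$, then $h$ near $z$ and $h$ near $f^m(z)$ differ by smooth
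changes of coordinate. So they have the same tangents, with the sign multiplied
by that of $Df^m(z)$. Also, if one of them is locally quasisymmetric, so is the
other. Preimages of $0$ are dense, so $h$ is quasisymmetric near $0$.

Let $\T$ be the set of tangents at $0$. It is non-empty, and its members are
odd and $M$-qs with a common $M$. Since $h$ is odd, each of them occurs with
both signs.

\paragraph{Pulling back a tangent.}
The points $f^n(v)$ with $n$ $U$-free are dense in $U$. Hence there are an open
interval $V\subset U$ and a sign $\sigma$ such that the returns of sign
$\sigma$ alone are dense in $V$. Until we know that $\ell=\hat\ell$, we read
(\ref{eq:P}) with the outer exponent $1/\hat\ell$.

\begin{lem}\label{lem:transfer}
If $H$ is a tangent with sign $\sigma$ at a point $z\in V$, then $P_wH\in\T$
for every $w\in\R$.
\end{lem}
\begin{proof}
Let $h_{z,r_j}\to H$. Choose $U$-free times $n_j\to\infty$ of sign $\sigma$
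such that $E_j=f^{n_j+1}$ satisfies
\[ E_j(0)=z+r_j(w+o(1)). \]
Define $\rho_j$ by $E_j(\rho_j)=E_j(0)+r_j$. In the tent model the interval $W$
has length at most $2s^{-n_j}$, so $\rho_j\to0$. By Lemma~\ref{lem:power},
$E_j(\rho_jx)=z+r_j(w+|x|^\ell+o(1))$. Therefore
\begin{equation}\label{eq:transfer}
\frac{h(E_j(\rho_jx))-h(E_j(0))}{h(E_j(\rho_j))-h(E_j(0))}
\longrightarrow\frac{H(w+|x|^\ell)-H(w)}{H(w+1)-H(w)} .
\end{equation}

The time $n_j$ is $h(U)$-free for $g$, and $h\circ E_j=\hat E_j\circ h$. With
$\hat\rho_j=h(\rho_j)$, the left side of (\ref{eq:transfer}) equals
\[ \frac{\hat E_j(\hat\rho_j\,h_{0,\rho_j}(x))-\hat E_j(0)}
        {\hat E_j(\hat\rho_j)-\hat E_j(0)} . \]
Here $h_{0,\rho_j}(x)$ is locally bounded, by quasisymmetry near $0$. Both
$\hat\rho_j$ and the denominator tend to $0$, and $\hat E_j(0)\to h(z)\in h(U)$.
Lemma~\ref{lem:power}, applied to $g$, shows that the expression is
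$|h_{0,\rho_j}(x)|^{\hat\ell}+o(1)$. Hence $h_{0,\rho_j}\to P_wH$.
\end{proof}

The interval $V$ contains a preimage of $0$. At that point every member of $\T$
is a tangent with sign $\sigma$. So $\T$ is invariant under all $P_w$.

\subsection{Proof of Theorem~\ref{th:1}}

\paragraph{The orders agree.}
Every $H\in\T$ fixes $0$ and $1$, and
$1+M^{-1}\le H(2x)/H(x)\le1+M$ for $x>0$. Hence $\log H(x)/\log x$ lies between
two positive constants, for all $x\ge2$ and all $H\in\T$. The map $P_0^nH$
belongs to $\T$, and
\[ \log P_0^nH(2)=\hat\ell^{-n}\log H(2^{\ell^n}) . \]
So $(\ell/\hat\ell)^n$ is bounded away from $0$ and infinity, and
$\ell=\hat\ell$.

\paragraph{Smoothness near the fixed point.}
Now let $\ell<2$. The family $\T$ is $\ell$-closed, so by
Proposition~\ref{prop:linear} it contains only the identity. The rest is a
linearization argument of a classical kind; compare \cite{SS}.

Let $q$ and $\hat q$ be the positive fixed points, with multipliers
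$\lambda,\hat\lambda<-1$. Let $L$ and $\hat L$ be $C^3$ linearizing coordinates
there, with derivative $1$ at the fixed points. The germ
$H=\hat L\circ h\circ L^{-1}$ satisfies
\begin{equation}\label{eq:self}
H(\lambda x)=\hat\lambda H(x),
\end{equation}
and this equation extends it to $\R$. For $\epsilon=\pm1$, the rescalings
$h_{q,r}$ with $r=\epsilon\lambda^{-2j}$ converge to
$H_\epsilon(x)=H(\epsilon x)/H(\epsilon)$.

Choose a preimage $z\in V$ of $q$. Its orbit avoids $0$, because the critical
orbit is infinite. So one of the maps $H_\epsilon$ is a tangent at $z$ with
sign $\sigma$. By Lemma~\ref{lem:transfer}, $P_0H_\epsilon$ is the identity.
This means that $H$ is linear on one half-line. Applying (\ref{eq:self}) twice
gives $\lambda^2=\hat\lambda^2$, so $\lambda=\hat\lambda$. Then (\ref{eq:self})
shows that $H$ is linear on $\R$. Thus $h$ is a $C^3$ diffeomorphism near $q$.

\paragraph{Smoothness everywhere.}
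If $Df(x)\ne0$, then $h$ is a $C^3$ diffeomorphism near $x$ exactly when it is
one near $f(x)$. The successive positive preimages of an interior point of the
core converge to $q$. A point of $(-1,f(v)]$ reaches the interior of the core
through negative points. So $h$ is a $C^3$ diffeomorphism on $(-1,v)$. It is
odd, so the same holds on $(-1,1)$. \qed

\section{Abundance of free returns}
\subsection{Proof of Proposition~\ref{prop:typical}}

In this proof we write the tent map in the affinely equivalent form
$T_s(x)=1-s|x|$, on $|x|\le1/(s-1)$. The critical value is $1$. We use one
result from the literature.

\begin{fact}[Brucks and Misiurewicz \cite{BM}]\label{fa:BM}
For almost every $s\in(\sqrt2,2)$ the critical orbit of $T_s$ is dense in the
core.
\end{fact}

The comparison of slope and phase below is in the spirit of \cite{BM} and
\cite{Br}. Fix a slope $s$ with dense critical orbit. Constants may depend
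on $s$.

\paragraph{There are infinitely many $(0,1)$-free times.}
Let $B_k$ be the image of $(0,1)$ under the $k$-th iterate of the inverse
branch $x\mapsto(1-x)/s$. Let $m$ be the first time with $T_s^m(1)\in B_k$.
Pull $B_k$ back along this piece of orbit. None of the $m$ intervals obtained
contains $0$, since otherwise the orbit would enter $B_k$ earlier. So $m$ is
$B_k$-free, and $m+k$ is $(0,1)$-free.

\paragraph{Dependence on the slope.}
Let $\epsilon_k$ be the sign of $T_s^k(1)$. Define polynomials by
\[ Y_0=1,\qquad Y_{k+1}(t)=1-t\epsilon_kY_k(t). \]
Then $Y_k(s)=T_s^k(1)\in[-1,1]$. So $|Y_{k+1}'(s)|$ differs from $s|Y_k'(s)|$
by at most $1$.

We claim that $|Y_k'(s)|>1/(s-1)$ for some $k$. If $s>3/2$, this holds with
$|Y_2'(s)|=2s-1$. If $s\le3/2$, then $Y_3=(t-1)^2(t+1)$ and $Y_4=1-tY_3$, so
that
\[ |Y_4'(s)|=(s-1)^2(s+1)+s(3s+1)(s-1)>3>1/(s-1). \]
It follows that there are $\alpha,\beta>0$ with
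$\alpha s^n\le|Y_n'(s)|\le\beta s^n$ for large $n$.

Consider the window $|t-s|\le Rs^{-n}$, where $R=2/\alpha$. The polynomial
$Y_n$ has degree $n$ and coefficients $\pm1$. Hence $Y_n''=O(n^2s^n)$ on the
window, and $Y_n'(t)=Y_n'(s)+O(n^2)$ there. Let $U=(1/3,2/3)$, let $J\subset U$
be an open interval, and let $n$ be a large $(0,1)$-free time for $T_s$. Since
$Y_n(s)\in(0,1)$, the window contains an interval of length at least
$|J|s^{-n}/(2\beta)$ on which $Y_n(t)\in J$.

\paragraph{The branch persists.}
For $t$ in the window and $x_n\in U$, define backwards
$x_k=\epsilon_k(1-x_{k+1})/t$. These maps are uniform contractions, so
$|\partial x_k/\partial t|\le C$. When $t=s$ we have
$\epsilon_kx_k\ge s^{k-n}/3$ for $k<n$, because $n$ is $(0,1)$-free. Thus,
throughout the window,
\[ \epsilon_kx_k\ge s^{-n}(s^k/3-CR). \]
This is positive for $k\ge k_0$, with $k_0$ independent of $n$. For $k<k_0$,
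the point $x_k$ tends uniformly to $T_s^k(1)\ne0$ as $n\to\infty$. So for large
$n$ every $x_k$ has sign $\epsilon_k$, and $x_0,\dots,x_n$ is an orbit of
$T_t$. If $Y_n(t)\in J$, the choice $x_n=Y_n(t)$ gives $x_0=1$. Then $n$ is
$U$-free for $T_t$, and $T_t^n(1)\in J$.

\paragraph{Conclusion.}
Let $A_J$ be the interior of the set of slopes which have a $U$-free return to
$J$. We have shown that no slope with dense critical orbit is a density point
of the complement of $A_J$. By Fact~\ref{fa:BM} and the Lebesgue density
theorem, the open set $A_J$ has full measure. It remains to intersect these
sets over all $J$ with rational endpoints. \qed

\subsection{Proof of the Corollary}

Let $q$ be the positive fixed point of $1-2|x|^\ell$. Put
\[ \psi_\epsilon(x)=x+\epsilon x(1-x^2)(x^2-q^2),\qquad
   f_{b,\epsilon}(x)=b\,(1-|\psi_\epsilon(x)|^\ell)-1 . \]
The Schwarzian derivative of $f_{b,\epsilon}$ is
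$S\psi_\epsilon-(\ell^2-1)\psi_\epsilon'^2/(2\psi_\epsilon^2)$. For small
$\epsilon$ and $0<b\le2$, the map is therefore in $\C_\ell$, and it is concave.
Its entropy is $\log2$ when $b=2$, and is smaller when $b<2$.

The map $f_{2,\epsilon}$ fixes $q$, with multiplier
$-2\ell q^{\ell-1}(1+2\epsilon q^2(1-q^2))$. By the implicit function theorem,
there are $b_0<2$ and a compact interval $\Lambda$ with the following property.
For each $\lambda\in\Lambda$, the positive fixed point has multiplier $\lambda$
along a curve $\epsilon=\epsilon(b,\lambda)$, $b_0\le b\le2$, which depends
continuously on $\lambda$. The entropies at the ends $b=b_0$ are at most
$\log s_0$, for some $s_0\in(\sqrt2,2)$.

Let $s\in(s_0,2)$ be a slope with dense free returns. By Fact~\ref{fa:tent},
each curve contains a map conjugate to $T_s$. Maps on different curves have
different multipliers, so they are not smoothly conjugate. By
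Theorem~\ref{th:1}, they are not quasisymmetrically conjugate. \qed

\section{Quadratic maps of class $C^2$}
\subsection{Statement of the inductive step}

\paragraph{Finite pairs.}
Put $\|G\|=\sup_{x\ne0}\,(|G''(x)|+|xG'''(x)|)$. Fix a polynomial
$Q(x)=a(1-x^2)-1$ which has a finite critical orbit and is conjugate to a tent
map. Then $1<a<2$. If $g$ is even and $C^2$, and $\|g-Q\|\le1/2$, then $g''<0$
and
\[ |g'g'''|\le\tfrac12\,(2a+\tfrac12)<\tfrac32\,(2a-\tfrac12)^2
   \le\tfrac32\,g''^2 . \]
So $g$ has negative Schwarzian derivative.

\begin{defi}
A {\bf finite pair} consists of two even $C^\infty$ self-maps $f,g$ of $[-1,1]$
which send $\pm1$ to $-1$, satisfy $\|f-Q\|<1/2$ and $\|g-Q\|<1/2$, and are
conjugate to the same tent map with a finite critical orbit. Its {\bf data} are
the slope, the two conjugacies to the tent map, and their inverses.
\end{defi}

Both maps belong to $\C_2$. By Fact~\ref{fa:tent}, their critical points are
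not periodic.

\begin{lem}\label{lem:cont}
If finite pairs converge in $C^1$ to a finite pair, their data converge
uniformly.
\end{lem}
\begin{proof}
The slopes converge by Fact~\ref{fa:tent}. Suppose that the orbit of $x$ under
a limit map $f$ first hits $0$ at time $m$. Then $f^m$ changes sign at $x$, and
the earlier iterates do not vanish there. So the preimage of $0$ with this
itinerary persists, and stays near $x$, under small perturbations. The same is
true for the tent map. Conjugacies match preimages with equal itineraries, and
these preimages are dense. Monotonicity now gives uniform convergence.
\end{proof}

\begin{prop}\label{prop:step}
Let $(f_0,g_0)$ be a finite pair, and let $m$, $M$ and $\delta>0$ be given.
There is a finite pair $(f,g)$ whose conjugacy is not $M$-qs, and such that:
\begin{itemize}
\item $f$ is $\delta$-close to $f_0$ in $C^m$;
\item $\|g-g_0\|<\delta$, and $g$ is $\delta$-close to $g_0$ in $C^m$ on
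$\{|x|\ge1/m\}$;
\item the data of the two pairs are $\delta$-close.
\end{itemize}
\end{prop}

\paragraph{Derivation of Theorem~\ref{th:2}.}
Start with $(Q,Q)$, and apply Proposition~\ref{prop:step} successively with
$m=M=1,2,\dots$. Choose the numbers $\delta$ to decrease so fast that the maps
and the data converge, with the limiting slope in $(\sqrt2,2)$. Choose them also
so that, for each $M$, a triple which violates the $M$-qs inequality at stage
$M$ still violates it in the limit. The limit maps are conjugate to the same
tent map. They have the required smoothness, and lie within $1/2$ of $Q$ in
$\|\cdot\|$. Their conjugacy is not $M$-qs for any $M$. \qed

\subsection{Proof of Proposition~\ref{prop:step}}

We may assume that $\delta<1/2-\|g_0-Q\|$. Let $\N$ be the set of finite pairs
which satisfy the three listed conditions, and for which $g-g_0$ is constant
near $0$. Suppose, for a contradiction, that all their conjugacies are $M$-qs.

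For a pair in $\N$, let $d$ be the distance from $0$ to
$\{f^n(0):n\ge1\}$. Let $\T$ be the set of all limits of rescalings
$(h_j)_{0,r_j}$, where the $h_j$ are conjugacies of pairs in $\N$, $r_j>0$ and
$r_j/d_j\to0$. This family is non-empty, and its members are odd and $M$-qs. It
is invariant under $H\mapsto H(cx)/H(c)$ for $c>0$.

Call $\beta$ {\em small} if it is an odd increasing $C^\infty$ diffeomorphism
of $\R$ which fixes $1$, equals the identity near $0$ and near infinity, and
satisfies $\|\beta^2-x^2\|<\delta/4$.

\begin{lem}\label{lem:perturb}
Let $\ell=2$. If $H\in\T$, $w\in\R$ and $\beta$ is small, then
$\beta^{-1}\circ P_wH\in\T$.
\end{lem}
\begin{proof}
Let $(h_j)_{0,r_j}\to H$. We fix a large $j$ and drop it from the notation.

\smallskip\noindent{\em Long branches near the critical value.}
Put $U=(-d/2,d/2)$, which lies in the core. Choose a periodic point $z\in U$
with $|z-wr|<r/j$. The closure of $U$ contains no point $f^n(0)$ with $n\ge1$.
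So every component of a preimage of $U$ is mapped onto $U$ diffeomorphically,
and its images stay away from $0$ before they arrive at $U$.

The critical orbit lands on a repelling periodic point. Take such a component
very close to this point. Pull it back $k$ times around the periodic orbit, and
then back along the critical orbit. We get intervals $W_k$ which converge to
$v$, and diffeomorphisms $f^{n_k}:W_k\to U$. The intervals $f^i(W_k)$,
$0\le i<n_k$, avoid a neighborhood of $0$ which does not depend on $k$.

\smallskip\noindent{\em Moving the critical value.}
Let $v_k\in W_k$ be the point sent to $z$ if $f^{n_k}|W_k$ is decreasing, and
the point sent to $-z$ otherwise. Take an even $C^\infty$ function $\chi$ which
equals $1$ near $0$. Let its support be so small that it misses the intervals
$f^i(W_k)$, the orbits of $\pm z$, and the images of all these under $h$. Put
\[ f_k=f+(v_k-v)\chi,\qquad g_k=g+(h(v_k)-h(v))\chi . \]
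These maps converge to $f$ and $g$ in $C^\infty$. Their critical values follow
the $f$-orbit of $v_k$ and the $g$-orbit of $h(v_k)$. So they have finite
critical orbits and the same kneading sequence.

They are therefore semi-conjugate to one tent map $T_{s_k}$, and $s_k$ tends to
the slope $s$ of $(f,g)$. If $0$ were periodic for $T_{s_k}$, its period would
be at most that of $z$. If this happened for infinitely many $k$, then $0$
would be periodic for $T_s$, which is false. By Fact~\ref{fa:tent} and
Lemma~\ref{lem:cont}, $(f_k,g_k)\in\N$ for large $k$.

Put $E_k=\pm f_k^{n_k+1}$ and $\hat E_k=\pm g_k^{n_k+1}$ near $0$, with the
sign chosen so that $E_k(0)=z$ and $\hat E_k(0)=h(z)$. Both maps increase with
$|x|$. Define $\rho_k,\hat\rho_k>0$ by
\[ E_k(\rho_k)=z+r,\qquad \hat E_k(\hat\rho_k)=h(z+r). \]
These numbers tend to $0$, while the critical orbit of $f_k$ stays a fixed
distance from $0$.

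\smallskip\noindent{\em Inserting $\beta$.}
Put $g_k^*(x)=g_k(\hat\rho_k\,\beta(x/\hat\rho_k))$. For large $k$, this changes
neither the critical orbit nor the branch from $h(W_k)$ onto $h(U)$. The
difference $g_k^*-g_k$ is supported where $g_k-g_0$ is constant, and it
vanishes near $0$. By Taylor's formula,
\[ \|g_k^*-g_k\|\longrightarrow\tfrac12|g''(0)|\,\|\beta^2-x^2\|<\delta . \]
Hence $\|g_k^*-g_0\|<\delta$ for large $k$. Also $g_k^*\to g$ in $C^1$. So
$(f_k,g_k^*)\in\N$ for large $k$, and its conjugacy $h_k^*$ tends uniformly to
$h$. Whenever $E_k(x)$ stays in a fixed compact part of $U$ and $k$ is large,
the conjugacy equation reads
\begin{equation}\label{eq:conj}
\hat E_k\bigl(\hat\rho_k\,\beta(h_k^*(x)/\hat\rho_k)\bigr)=h_k^*(E_k(x)).
\end{equation}

\smallskip\noindent{\em The limit.}
Now let $j\to\infty$, with $k=k(j)$ growing sufficiently fast. We have
$r/d\to0$, and by Fact~\ref{fa:qs} also $h(r)/h(d/2)\to0$. So
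Lemma~\ref{lem:power} applies to both $E_k$ and $\hat E_k$. It gives
$E_k(\rho_kx)=r(w+x^2+o(1))$, and consequently
\[ \frac{h_k^*(E_k(\rho_kx))-h(z)}{h(z+r)-h(z)}\longrightarrow(P_wH(x))^2 . \]
It also gives
\[ \frac{\hat E_k(\hat\rho_kx)-h(z)}{h(z+r)-h(z)}\longrightarrow x^2 . \]
Since $\hat E_k$ increases with $|x|$, these two limits and (\ref{eq:conj})
imply
\[ \beta\bigl(h_k^*(\rho_kx)/\hat\rho_k\bigr)\longrightarrow P_wH(x). \]
Taking $x=1$ shows that $h_k^*(\rho_k)/\hat\rho_k\to1$. Therefore
$(h_k^*)_{0,\rho_k}\to\beta^{-1}\circ P_wH$, and this limit belongs to $\T$.
\end{proof}

\paragraph{The contradiction.}
Taking $\beta$ to be the identity, we see that $\T$ is $2$-closed. Let $\Sigma$
be its set of pairs of ratios. For $\ell=2$ we have $y(r_*)=0$. Choose
$(r_*,\hat r)\in\Sigma$ with $|y(\hat r)|$ maximal. A small $\beta$ can move
$\sqrt{\hat r}$ slightly in either direction. Choose it so that
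\[ r'=\bigl(\beta^{-1}(\sqrt{\hat r})\bigr)^2
   \quad\mbox{satisfies}\quad |y(r')|>|y(\hat r)| . \]

Take triples $p_1<p_2<p_3$ and maps $H\in\T$ whose pairs of ratios tend to
$(r_*,\hat r)$. By rescaling, we may assume that $p_3-p_1=1$. The maps
$\beta^{-1}\circ P_{p_1}H$ belong to $\T$. They send quadruples which tend to
$(-1,-\sqrt{r_*},\sqrt{r_*},1)$ onto quadruples which tend to
$(-1,-\sqrt{r'},\sqrt{r'},1)$. As in the proof of Lemma~\ref{lem:landen}, we
conclude that $(r_*,\theta(r'))\in\Sigma$. By Lemma~\ref{lem:expand},
\[ |y(\theta(r'))|=|y(r')|>|y(\hat r)| . \]
This contradicts the choice of $\hat r$, and proves
Proposition~\ref{prop:step}. \qed

\end{document}
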